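# A finite group whose automorphism tower grows without bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finite group $G$ for which the orders of $G,\ \operatorname{Aut}G,\ \operatorname{Aut}\operatorname{Aut}G,\dots$ strictly increase. This solves Problem 11.123 of the Kourovka Notebook. It also answers Hamkins's question whether the $\omega$-th term of the automorphism tower of a finite group can be infinite. In addition, for every infinite cardinal $\kappa$ we construct a group of cardinality $\kappa$ whose tower has height $(2^\kappa)^+$. Thus neither Wielandt's theorem nor Thomas's bound extends to groups with centre.

## 1. Introduction

The automorphism tower of a group $G$ is defined by $G_0=G$ and $G_{\alpha+1}=\operatorname{Aut}G_\alpha$. At limit stages one takes the direct limit along the maps $x\mapsto\operatorname{inn}x$. The height $\tau(G)$ is the least $\alpha$ such that $G_\alpha$ is complete, that is, centreless with only inner automorphisms.

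**Known results for finite groups.** Wielandt [W] proved in 1939 that the tower of a finite centreless group has finite height. The case of groups with centre was raised by Scott in 1964 (see [H2]). The dihedral group of order 8 has height $\omega+1$, although all its finite-stage terms are isomorphic. Thomas found finite groups of height $\omega+n$ (see [H1]). Ochoa [O] recently classified two families of finite groups with centre that satisfy $\operatorname{Aut}G\cong G$. Two questions remained open.

* Is there a finite group $G$ such that the $G_n$, $n<\omega$, include infinitely many non-isomorphic groups? [KN, Problem 11.123]
* Is there a finite group $G$ such that $G_\omega$ is infinite? [H1]

Even the question whether the sequence always stabilizes is recorded as open in [GGJS].

**Known results for infinite groups.** For infinite centreless $G$, Thomas [T1, T2] proved $\tau(G)<(2^{|G|})^+$. Following consistency results of Just, Shelah and Thomas [JST], Shelah [S] obtained $\tau(G)\ge2^{|G|}$ when $|G|$ is a singular strong limit cardinal of uncountable cofinality. Halevi and Kaplan [HK] obtained $\tau(G)=|G|^+$ in every infinite cardinality. For arbitrary groups, Hamkins [H1, H2] proved that the tower terminates and asked how tall it can be. To my knowledge, no group violating Thomas's bound was known.

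**Theorem A.** *There is a finite group $G$ with $|G_0|<|G_1|<|G_2|<\cdots$. For each $n<\omega$, the centre of $G_n$ has order 27, and $\mathrm{PSL}_{6n+7}(3)$ is a composition factor of $G_{n+1}$ but not of $G_n$. Moreover, $|G_\omega|=\aleph_0$ and $|G_{\omega+1}|=2^{\aleph_0}$.*

**Theorem B.** *For every infinite cardinal $\kappa$ there is a group $G$ of cardinality $\kappa$, with centre of order 2, such that $\tau(G)=(2^\kappa)^+$.*

We do not decide whether a finite group can have a tower of uncountable height.

**Method.** Shelah [S], following [T1, JST], controls an automorphism tower through an exactly computed normalizer tower in a semidirect product built for the purpose. He makes the normalizer tower follow the rank function of a well-founded order, and he produces the large ambient group from an inverse limit of small groups. Theorem B uses all three ideas.

Theorem A uses the first idea, together with a new device that regenerates the centre. Let $C=\mathbb F_3[\mathbb Z/3]$, and let $C^\times$ act on $S=\operatorname{End}_{\mathbb F_3}(C)$ by conjugation. The invariants and the coinvariants of $S$ are both copies of $C$. For suitable $L$, the linear maps from coinvariants to invariants therefore form a new copy of $S$ in $\operatorname{Aut}(S\rtimes L)$. To repeat this indefinitely, we must keep the automorphisms of the algebra $C$ out of the tower. A normalizer tower of height one, computed in §3, passes this rigidity from each stage to the next.

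## 2. Split extensions

Groups act on the left. We write $\operatorname{Cen}_X(Y)$ for a centralizer and $M^X$ for a module of fixed points. For finite $X$, let $X^{(\infty)}$ be the last term of the derived series, and put
$$d(X)=\dim\operatorname{Hom}(X,\mathbb F_3).$$

For an $L$-module $M$, let $Z^1(L,M)$ be the group of maps $z:L\to M$ with $z(xx')=z(x)+xz(x')$. Call $(\beta,\varphi)\in\operatorname{Aut}L\times\operatorname{Aut}M$ *compatible* if $\varphi(xy)=\beta(x)\varphi(y)$ for all $x\in L$ and $y\in M$. The following lemma is standard.

**Lemma 1.** *If $M$ is characteristic in $M\rtimes L$, then*
$$\operatorname{Aut}(M\rtimes L)=Z^1(L,M)\rtimes\{\text{compatible pairs}\},$$
*where $(\beta,\varphi)$ acts on cocycles by $z\mapsto\varphi z\beta^{-1}$. Conjugation by $y\in M$ is the coboundary $x\mapsto y-xy$. Conjugation by $x\in L$ is the pair $(\operatorname{inn}x,\ x|_M)$.*

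*Proof.* A cocycle acts by $(y,x)\mapsto(y+z(x),x)$, and a compatible pair acts by $(y,x)\mapsto(\varphi y,\beta x)$. Every automorphism induces a compatible pair on the quotient $L$ and the subgroup $M$. Those inducing the trivial pair are exactly the cocycles. The remaining formulas follow by direct computation. ∎

## 3. A normalizer tower

### The algebras $C$ and $D$

Put
$$k=\mathbb F_3,\qquad C=k[g]/(g^3-1),\qquad t=g-1,\qquad U=1+tC.$$
Then $C^\times=\{\pm1\}\times U$, and $U$ is elementary abelian of order 9, with basis $g$ and $h=1-t^2$.

Let $\partial$ be the derivation of $C$ with $\partial g=g$. Every derivation of $C$ has the form $a\partial$ with $a\in C$. The logarithmic derivative $\delta(c)=c^{-1}\partial c$ is a homomorphism $U\to(C,+)$, and
$$\delta(g)=1,\qquad \delta(h)=s:=t+t^2 .$$
The elements $1,s,s^2$ form a basis of $C$. In particular, $\delta$ is injective and $s$ generates the algebra $C$.

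Let $D=C[v]/(v^2)$. The algebra automorphisms of $D$ that preserve $vD$ and induce the identity on $D/vD=C$ are
$$\theta_{a,b}(c+c'v)=c+(a\,\partial c+bc')v\qquad(a\in C,\ b\in C^\times).$$
They form a soluble group $\Delta\cong C\rtimes C^\times$, with $[\Delta,\Delta]=\{\theta_{a,1}:a\in C\}$ and $d(\Delta)=2$.

Writing units as $\pm c(1+wv)$ identifies $D^\times$ with $\{\pm1\}\times Y$, where $Y=U\times(C,+)$. In these coordinates,
$$\theta_{a,b}(c,w)=(c,\ a\delta(c)+bw).\tag{1}$$

### The module $M(m)$

Consider the group of homomorphisms
$$V=\operatorname{Hom}(D^\times,C)=\operatorname{Hom}(Y,C)=B\oplus F,$$
where $B$ consists of the homomorphisms depending only on $c$, and $F$ of those depending only on $w$. The algebra $C$ acts on values, and $\Delta$ acts by $f\mapsto f\circ\theta^{-1}$. Evaluation at $g$ and $h$ identifies $B$ with $C^2$, so that $\delta=(1,s)\in B$.

For $m\ge7$, let $T=Ce$ and $J=C^m$ be free $C$-modules of ranks $1$ and $m$. Put
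$$M=M(m)=T\oplus J\oplus B\oplus F,\qquad M_+=T\oplus J\oplus B .$$
Thus $\dim_kM=3m+18$. Let $\Delta$ act trivially on $T\oplus J$ and as above on $V$. Make $M$ a faithful $D$-module by
$$v(ce)=c\delta,\qquad v(J\oplus V)=0 .$$
These actions of $\Delta$ and $D$ on $M$ commute. (In the application, the copy of $D$ used to define $V$ comes from the preceding stage of the tower.) Define
$$\Omega=\operatorname{Cen}_{\mathrm{GL}_k(M)}(\Delta).$$

**Lemma 2.**

*(a) $\Delta$ acts faithfully on $M$, and $M^\Delta=M^{[\Delta,\Delta]}=M_+$.*

*(b) Restriction to $M_+$ identifies $\Omega$ with the group of all $\varphi\in\mathrm{GL}_k(M_+)$ that preserve $B=C^2$ and act on it as $\varphi_0\oplus\varphi_0$ for some $\varphi_0\in\mathrm{GL}_k(C)$. In particular, $\Delta\cap\Omega=1$.*

*Proof.* By (1), $\Delta$ is faithful on $Y$, hence on $V$, and it fixes $M_+$ pointwise. For $f\in F$, the difference $f\circ\theta_{a,1}-f$ is the element $c\mapsto f(a\delta(c))$ of $B$. Its value at $g$ is $f(a)$. This proves (a).

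Since $\delta$ is injective, these differences exhaust $B$. Also $\theta_{0,-1}$ acts as $-1$ on $F$. Hence $[M,\Delta]=V$.

We next show that $\operatorname{End}_\Delta(Y)=k$. An endomorphism commuting with all $\theta_{0,b}$ has the form $(c,w)\mapsto(\psi(c),\gamma w)$ with $\gamma\in C$. Commuting with $\theta_{1,1}$ gives $\delta\psi=\gamma\delta$. Thus multiplication by $\gamma$ preserves $\delta(U)=k+ks$. So $\gamma$ and $\gamma s$ both lie in $k+ks$, which forces $\gamma\in k$. Injectivity of $\delta$ shows that $\psi$ is the same scalar.

As $V=Y^*\otimes_kC$, it follows that $\operatorname{End}_\Delta(V)=\operatorname{End}_k(C)$, acting on values. Elements of $\Omega$ preserve $M_+=M^\Delta$ and $V=[M,\Delta]$. Since $M=M_++V$ and $M_+\cap V=B$, part (b) follows. ∎

From now on we describe elements of $\Omega$ by their restrictions to $M_+$.

### The group $Q$

Define $\nabla:T\to B$ by $\nabla(ce)=(\partial c)\delta$. Let $\mathcal A$ be the set of endomorphisms of $M_+=T\oplus J\oplus B$ of the form
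$$\varphi=\begin{pmatrix}\lambda&0&0\\ *&\mu&0\\ *+a\nabla&*&\gamma\end{pmatrix},
\qquad \lambda,\gamma,a\in C,\quad \mu\in\operatorname{Mat}_m(C),\tag{2}$$
where the stars are arbitrary $C$-linear maps. For $c\in C$, the map $\nabla c-c\nabla=(\partial c)v$ is $C$-linear. Hence $\mathcal A$ is a $k$-algebra. It contains $D$, and
$$\varphi c-c\varphi=a(\partial c)v,\qquad \varphi v=\gamma v,\qquad v\varphi=\lambda v.\tag{3}$$

Put $Q=Q(m)=\mathcal A^\times$, so that $D^\times\le Q\le\Omega$. By (3), an element $\varphi\in Q$ normalizes $D$ and induces $\theta_{a/\lambda,\,\gamma/\lambda}$ on it. Conjugation therefore gives a surjection
$$Q\longrightarrow\Delta.\tag{4}$$

We need two further properties of $Q$.

* Reducing the diagonal blocks modulo $t$ maps $Q$ onto $\{\pm1\}\times\mathrm{GL}_m(3)\times\{\pm1\}$, with kernel a 3-group. So the only nonabelian composition factor of $Q$ is $\mathrm{PSL}_m(3)$.
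* We have $d(Q)=6$. Indeed, the subgroup belonging to each off-diagonal block is inverted by a diagonal sign matrix, so it lies in $[Q,Q]$. Since $C$ is local and $m\ge3$, the group $\mathrm{SL}_m(C)$ is generated by elementary matrices and is perfect. Hence $Q/[Q,Q]\cong(C^\times)^3$.

**Lemma 3.** $N_\Omega(D^\times)=Q=N_\Omega(Q)$.

*Proof.* Suppose $\varphi\in\Omega$ normalizes $D^\times$. It then normalizes its span $D$. On $M_+$, elements of $vD$ have rank at most 3, while all other elements of $D$ have rank at least $m+2$. Hence $\varphi$ normalizes $vD$ and induces an automorphism $\sigma$ of $C$.

Since $vB=0$, the map $\varphi$ is $\sigma$-semilinear on $B$. In Lemma 2(b) we therefore have $\varphi_0(c)=\gamma\sigma(c)$, where $\gamma=\varphi_0(1)$ is a unit. Also $\varphi$ preserves $vD\cdot M_+=C\delta$, so
$$\varphi(\delta)=\gamma\,(1,\sigma(s))\in C\,(1,s).$$
Thus $\sigma(s)=s$, and so $\sigma=1$.

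By (4), after multiplying by an element of $Q$ we may assume that $\varphi$ commutes with $D$. Then $\varphi$ is $C$-linear, preserves $\ker v=J\oplus B$, and acts on $B$ by an element of $C$. Hence $\varphi\in Q$. This proves the first equality.

Now suppose $\varphi\in\Omega$ normalizes $Q$. It then normalizes its span $\mathcal A$, and so permutes the $\mathcal A$-submodules of $M_+$. It preserves $B$. It also preserves $J\oplus B$, because $(J\oplus B)/B$ is the largest submodule of $M_+/B$ whose composition factors all have dimension $m$. Thus $\varphi$ is block triangular.

Let $\varphi'$ be its block diagonal part, and let $p_T,p_J,p_B\in\mathcal A$ be the three projections. Then
$$\varphi\varphi'^{-1}=\sum_i(\varphi p_i\varphi^{-1})\,p_i\in\mathcal A .$$
So we may assume $\varphi=\operatorname{diag}(\varphi_T,\varphi_J,\varphi_B)$. Such a map normalizes each block of $\mathcal A$.

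In particular, $\varphi_B$ is $\sigma$-semilinear for some $\sigma\in\operatorname{Aut}C$. For every $f\in\operatorname{Hom}_C(J,B)$, the map $\varphi_B^{-1}f\varphi_J$ is $C$-linear, so $f\varphi_J$ is $\sigma$-semilinear. These $f$ separate points, so $\varphi_J$ is $\sigma$-semilinear. The same argument with $\operatorname{Hom}_C(T,J)$ shows that $\varphi_T$ is $\sigma$-semilinear.

Hence $\varphi$ normalizes $C$. It then also normalizes $\{xc-cx:x\in\mathcal A,\ c\in C\}$, which equals $Cv$ by (3). So $\varphi$ normalizes $D$, and $\varphi\in Q$ by the first equality. ∎

## 4. A growing sequence of complete groups

Let $K$ be a finite group equipped with a surjection $\pi:K\to\Delta$. Call $K$ **good, with parameter $m$,** if:

* (G1) $K$ is complete;
* (G2) $\operatorname{Cen}_K(\ker\pi)=1$;
* (G3) $\operatorname{Cen}_K(K^{(\infty)})$ has odd order;
* (G4) $m=d(K)-6\ge7$, and no $\mathrm{PSL}_j(3)$ with $j\ge m$ is a composition factor of $K$.

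**Lemma 4.** *There is a good group with parameter 7.*

*Proof.* Let $\Gamma=\Delta\times(\mathbb Z/3)^{11}$, so that $d(\Gamma)=13$. Frucht's theorem [F] says that every finite group is the automorphism group of a finite simple graph. Choose such a graph $(\mathcal V,\mathcal E)$ for $\Gamma$.

The simple group $\Sigma=\mathrm{Sp}_6(2)$ has no outer automorphisms, and its natural module $A=\mathbb F_2^6$ is absolutely irreducible. Let $A_i$ be the natural module of the $i$-th factor of $\Sigma^{\mathcal V}$. Put
$$W=\bigoplus_{\{i,j\}\in\mathcal E}A_i\otimes A_j,\qquad \Pi=\Sigma^{\mathcal V}\rtimes\Gamma,\qquad K=W\rtimes\Pi,$$
where $\Gamma$ permutes the indices. Let $\pi$ be the projection to $\Delta$.

The subgroup $\Sigma^{\mathcal V}$ has trivial centralizer in $\Pi$ and no nonzero fixed point on $W$. So $K^{(\infty)}=W\rtimes\Sigma^{\mathcal V}$ has trivial centralizer in $K$. This gives (G2), (G3) and $Z(K)=1$. Condition (G4) holds with $m=7$.

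The subgroup $W=O_2(K)$ is characteristic, so Lemma 1 applies. Since $H^0(\Sigma,A)=0$, the Künneth formula gives $H^0(\Sigma^{\mathcal V},W)=H^1(\Sigma^{\mathcal V},W)=0$. Inflation–restriction gives $H^1(\Pi,W)=0$, so all cocycles give inner automorphisms.

Let $(\beta,\varphi)$ be a compatible pair. The automorphism $\beta$ preserves the socle $\Sigma^{\mathcal V}$ of $\Pi$, so it is conjugation by an element of $\operatorname{Aut}(\Sigma^{\mathcal V})=\Sigma\wr\operatorname{Sym}(\mathcal V)$. The summands of $W$ are pairwise non-isomorphic, absolutely irreducible $\Sigma^{\mathcal V}$-modules, so $\varphi$ permutes them. Hence the permutation of $\mathcal V$ induced by $\beta$ preserves $\mathcal E$, and $\beta$ is inner. We may therefore assume $\beta=1$. Then $\varphi$ acts on each summand by a scalar in $\mathbb F_2^\times$, so $\varphi=1$. This proves (G1). ∎

Let $K$ be good with parameter $m$, acting on $M=M(m)$ through $\pi$. Define
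$$L(K)=M\rtimes(K\times D^\times)\ \trianglelefteq\ K^+=M\rtimes(K\times Q).$$
Equip $K^+$ with the surjection $\pi^+:K^+\to Q\to\Delta$ given by (4).

**Proposition 5.** *The group $L(K)$ is centreless, and conjugation identifies $\operatorname{Aut}L(K)$ with $K^+$. The group $K^+$ is good with parameter $m+6$.*

*Proof.* Let $\varepsilon=-1\in D^\times$. An element of $K^+$ that centralizes $\varepsilon$ lies in $K\times Q$. If it also centralizes $K$, it lies in $Q$. If it further centralizes $M$, it is trivial. Thus
$$\operatorname{Cen}_{K^+}\big(M\rtimes(K\times\langle\varepsilon\rangle)\big)=1.\tag{5}$$
So $L(K)$ and $K^+$ are centreless, and $K^+$ satisfies (G2).

Let $H$ be either $D^\times$ or $Q$, and put $X=M\rtimes(K\times H)$. We show that $\operatorname{Aut}X=K^+$ in both cases.

*Step 1: $M$ is characteristic in $X$.*

Since $\Delta$ is soluble, $P=K^{(\infty)}$ centralizes $MH$ and is normal in $X$. The quotient $X/P$ has no nonabelian composition factor other than $\mathrm{PSL}_m(3)$. In any quotient of $X$ with that property, the image of $P$ is perfect and, by (G4), soluble, so it is trivial. Therefore $P$ is characteristic in $X$.

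By (G3), $H$ has odd index in
$$\operatorname{Cen}_X(P)=M\rtimes(\operatorname{Cen}_K(P)\times H).$$
By Sylow's theorem, every involution centralizing $P$ is conjugate into $H$.

Let $\alpha\in\operatorname{Aut}X$. Then $\alpha(\varepsilon)$ is conjugate to an involution $\eta\in H$. As $M=[X,\varepsilon]$, we have $\alpha(M)=[X,\eta]$, a normal subgroup of order $3^{3m+18}$. It suffices to show $\eta=\varepsilon$. If $H=D^\times$, this holds because $\varepsilon$ is its only involution.

Let $H=Q$. The group $\mathrm{GL}_m(3)$ has no nontrivial normal 3-subgroup, so the image of $\eta$ in it is central. Thus $\eta$ agrees with a diagonal sign matrix modulo a normal 3-subgroup of $Q$. By Sylow's theorem we may assume
$$\eta=\operatorname{diag}(\eta_T,\eta_J,\eta_B),\qquad \eta_T,\eta_J,\eta_B\in\{\pm1\}.$$
The subgroup $[X,\eta]$ contains every element of order 3 that $\eta$ inverts.

* If $\eta_J\ne\eta_B$, it contains $1+\operatorname{Hom}_C(J,B)$, which has order $3^{6m}$.
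* If $\eta_T\ne\eta_J$, it contains $1+\operatorname{Hom}_C(T,J)$. Being normal, it also contains $J$, the commutator of this subgroup with $T$. Its order is again at least $3^{6m}$.

Both cases are impossible, since $6m>3m+18$. So the three signs agree, and $\eta=\varepsilon$.

*Step 2: $\operatorname{Aut}X=K^+$.*

For a cocycle $z:K\times H\to M$, the identity $z(x\varepsilon)=z(\varepsilon x)$ gives $2z(x)=(1-x)z(\varepsilon)$. So $z$ is a coboundary. By Lemma 1 it remains to consider a compatible pair $(\beta,\varphi)$.

By Lemma 2, the kernel of the action of $K\times H$ on $M$ is $\ker\pi$. By (G2), its centralizer in $K\times H$ is $H$. Hence $\beta(H)=H$. By (G1), after composing with an inner automorphism we may assume that $\beta$ is trivial modulo $H$.

For $x\in K$, write $\beta(x)=x\chi(x)$ with $\chi(x)\in H$. Since $\beta(x)$ centralizes $H$, the map $\chi$ is a homomorphism $K\to Z(H)$, and so is trivial on $[K,K]$. Therefore $\varphi$ commutes with $[\Delta,\Delta]$ and preserves $M_+$. For $y\in M_+$ we get
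$$\varphi(y)=\varphi(xy)=x\chi(x)\varphi(y)=\chi(x)\varphi(y).$$
By Lemma 2(b), $\chi=1$.

Thus $\varphi\in\Omega$, and $\beta|_H$ is conjugation by $\varphi$. Lemma 3 gives $\varphi\in N_\Omega(H)=Q$. So every automorphism of $X$ is conjugation by an element of $K^+$, which is unique by (5). This proves $\operatorname{Aut}L(K)=K^+$, and it proves (G1) for $K^+$.

*Step 3: $K^+$ satisfies (G3) and (G4).*

Suppose an involution centralizes $(K^+)^{(\infty)}$. It centralizes $P$, so after conjugation we may assume that it lies in $Q$ and has the form (2). The normal subgroup $(K^+)^{(\infty)}$ contains $\mathrm{SL}_m(C)$. Taking commutators shows that it also contains $J$, $B$ and $1+\operatorname{Hom}_C(T,J)$. Centralizing these three subgroups forces, in turn, $\mu=1$, $\gamma=1$ and $\lambda=1$. The involution is then a 3-element, which is absurd. This proves (G3).

Finally, $M=[M,\varepsilon]$, so $d(K^+)=d(K)+d(Q)=d(K)+6$. The only new nonabelian composition factor is $\mathrm{PSL}_m(3)$. This proves (G4) with parameter $m+6$. ∎

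## 5. Regenerating the centre: proof of Theorem A

Let $R=C[v]/(v^3)$, so that $R/v^2R=D$. Define an algebra embedding $\iota:C\to R$ by $\iota(g)=g(1+v)$. Then $\iota(c)\equiv c+(\partial c)v\pmod{v^2}$.

Let $S$ be the additive group of $R$, with $c\in U$ acting as multiplication by
$$\xi(c)=\iota(c)c^{-1}\equiv1+\delta(c)v\pmod{v^2}.\tag{6}$$
Thus $\xi(g)=1+v$, and $\xi(h)=1+v\tilde s$ for some $\tilde s\equiv s\pmod v$. In particular, $[S,U]=vS$ and $S^U=v^2S$.

There is an isomorphism of $U$-modules
$$S\cong\operatorname{End}_k(C),\tag{7}$$
where $U$ acts on the right-hand side by conjugation. To see this, let $p$ be a matrix unit for the basis $1,g,g^2$ of $C$. The nine elements $\iota(g)^ig^j$ form a basis of $R$, and the nine maps $g^ipg^j$ are all the matrix units. So $\iota(c)c'\mapsto c\,p\,c'$ defines the isomorphism.

Put
$$I=\{\psi\in\operatorname{End}_k(S):\ \psi(vS)=0,\ \psi(S)\subseteq v^2S\}.$$

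**Lemma 6.** *We have $\operatorname{Aut}_U(S)=(1+I)\rtimes D^\times$, where $D^\times$ is embedded by a homomorphic section of $R^\times\to D^\times$. The conjugation action of $D^\times$ on $1+I$ factors through the projection $D^\times\to U$, and $1+I\cong S$ as a $U$-module.*

*Proof.* Both $R$ and $I$ commute with $U$. Conversely, let $\varphi\in\operatorname{End}_U(S)$. It commutes with $v$ and $v\tilde s$, so $v(\varphi\tilde s-\tilde s\varphi)=0$. As $\ker v=v^2S$, the map induced by $\varphi$ on $S/v^2S=D$ commutes with $v$ and $\tilde s$. These generate $D$, so the induced map is multiplication by the image of some $r\in R$. Then $\psi=\varphi-r$ has image in $v^2S$, and $\psi v=v\psi=0$. Hence $\psi\in I$.

So $\operatorname{End}_U(S)=R+I$. Here $I$ is an ideal with $I^2=0$ and $R\cap I=v^2R$, and the quotient by $I$ is $D$.

Every element of the maximal ideal of $R$ has cube zero. So $R^\times$ is the product of $\{\pm1\}$ and an elementary abelian 3-group, and $R^\times\to D^\times$ splits.

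Finally, $1+I\cong\operatorname{Hom}_k(S/vS,v^2S)\cong\operatorname{End}_k(C)$. An element of $R^\times$ acts on this group as conjugation by its image in $C^\times$, and $-1$ acts trivially. Now apply (7). ∎

For a good group $K$, let $\rho:L(K)\to D^\times\to U$ be the projection. Let $L(K)$ act on $S$ through $\rho$, and put
$$\mathcal G(K)=S\rtimes L(K).$$

**Proposition 7.** *The centre of $\mathcal G(K)$ has order 27, and $\operatorname{Aut}\mathcal G(K)\cong\mathcal G(K^+)$.*

*Proof.* Write $L=L(K)$, and let $m$ be the parameter of $K$. The group $L$ is centreless and acts trivially on each $v^iS/v^{i+1}S$. So $S$ is the hypercentre of $\mathcal G(K)$, and is characteristic. The centre is $S^U=v^2S$, of order 27.

By Proposition 5, $\operatorname{Aut}L=K^+$. This group acts on $L/M=K\times D^\times$ by inner automorphisms on the first factor and through $\pi^+$ on the second. By (1), every $\beta\in\operatorname{Aut}L$ therefore satisfies $\rho\beta=\rho$. Lemmas 1 and 6 give
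$$\operatorname{Aut}\mathcal G(K)=Z^1(L,S)\rtimes\big(K^+\times((1+I)\rtimes D^\times)\big).\tag{8}$$

We compute the $R$-module $Z^1(L,S)$. Let $e$ be the cocycle $e(x)=\xi(\rho x)-1$, and let $z$ be any cocycle. The normal subgroup $M\langle\varepsilon\rangle$ acts trivially on $S$ and is generated by involutions, so $z$ vanishes on it. Thus $z$ factors through $K\times D^\times$.

In this group $g\in D^\times$ is central, and it acts on $S$ as $1+v$. From $0=z(g^3)=v^2z(g)$ we get $z(g)=rv$ for some $r\in R$. The cocycle $z'=z-re$ vanishes at $g$. The identity $z'(gx)=z'(xg)$ then gives $vz'(x)=0$. So $z'$ is a homomorphism into $v^2S$.

Identify $v^2S$ with $C$. By (6), $ve$ is the homomorphism $\delta\rho$. For $c\in C$, the value $(ce)(g)=cv$ lies in $v^2S$ only if $c=0$. Consequently
$$Z^1(L,S)=Ce\ \oplus\ \operatorname{Hom}(K,C)\ \oplus\ \operatorname{Hom}(D^\times,C).$$

The first summand is free over $C$ of rank 1, the second is free of rank $d(K)=m+6$, and the third is $V$. The element $v$ sends $ce$ to $c\delta\in B$ and kills the other two summands. The group $K^+$ acts trivially on the first two summands, and acts on $V$ through $\pi^+$. Hence
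$$Z^1(L,S)\cong M(m+6)\quad\text{as a }(K^+\times D^\times)\text{-module}.$$

All the cocycles take values in $vS$, so $1+I$ centralizes $Z^1(L,S)$. We can therefore rewrite (8) as
$$(1+I)\rtimes\big(M(m+6)\rtimes(K^+\times D^\times)\big)=(1+I)\rtimes L(K^+).$$
By Lemma 6, this is $\mathcal G(K^+)$. ∎

**Proof of Theorem A.** Take $K_0$ from Lemma 4, put $K_{n+1}=K_n^+$, and let $G=\mathcal G(K_0)$. By Propositions 5 and 7, $K_n$ is good with parameter $6n+7$, and $G_n\cong\mathcal G(K_n)$. Write $M_n=M(6n+7)$. Then
$$|G_n|=|S|\,|M_n|\,|K_n|\,|D^\times|$$
is strictly increasing. The nonabelian composition factors of $G_n$ are those of $K_n$. This proves all the assertions about finite stages.

Let $j:G_n\to G_{n+1}$ be the natural map, and let $N_n$ be the kernel of $\rho$ on $L(K_n)$. Thus $M_nK_n\le N_n\le K_{n+1}$. Lemma 1 gives three facts:

* $j$ restricts to the inclusion $N_n\to K_{n+1}$;
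* $j(S)\le M_{n+1}$;
* $j(G_n)\le S\rtimes N_{n+1}$, because $\xi(c)\equiv1\pmod v$.

It follows that $j^2(G_n)\le N_{n+2}$ and $j^3(G_n)\le K_{n+3}$. Therefore $G_\omega=\bigcup_nK_n$, which is countably infinite.

Let $\varepsilon_n\in K_{n+1}$ be the element $-1$ of $Q(6n+7)$. It centralizes $K_n$ and inverts $M_n$. It centralizes $M_i$ for $i>n$ as well, since it lies in the kernel of $K_i\to\Delta$.

For $A\subseteq\omega$, conjugation by $\prod_{n\in A,\,n<r}\varepsilon_n$ is eventually constant on each $K_i$ as $r\to\infty$. The limit is an automorphism of $G_\omega$ of order at most 2, and it inverts $M_n$ exactly when $n\in A$. Hence $|G_{\omega+1}|=2^{\aleph_0}$. ∎

## 6. Proof of Theorem B

The notation of §§3–5 is no longer in force. Fix an infinite cardinal $\kappa$ and put $\lambda=2^\kappa$. We use four known facts.

1. For every structure of cardinality $\kappa$ in a language of size at most $\kappa$, there is a field of cardinality $\kappa$ with an isomorphic automorphism group ([FK]; see [T3, Chapter 4]).
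2. For an infinite field $F$, the group $\mathrm{PSL}_3(F)$ is simple, and its automorphism group is $\mathrm{PGL}_3(F)\rtimes(\operatorname{Aut}F\times\mathbb Z/2)$ [SW].
3. If $P$ is nonabelian simple and $P\le X\le\operatorname{Aut}P$, then $X$ is centreless, every nontrivial normal subgroup of $X$ contains $P$, and $\operatorname{Aut}X=N_{\operatorname{Aut}P}(X)$. In particular, $\operatorname{Aut}P$ is complete (Burnside).
4. The ultrapower of a countably infinite set by a regular ultrafilter on $\kappa$ has cardinality $2^\kappa$ [CK, §4.3].

### The group

Let $W_0$ be a countably infinite elementary abelian 2-group, and let $A_0=\mathbb F_2[W_0]$. Form the full direct powers $W=W_0^\kappa$ and $A=A_0^\kappa$, with $W$ acting on $A$ by multiplication. Let $E=\mathbb F_2^2$. Stars denote full linear duals. Put
$$\Gamma=\big(E^*\oplus(E\otimes A)\big)\rtimes\big(\mathrm{GL}(E)\times W\big).$$

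Replacing $\kappa$ by its finite subsets expresses $\Gamma$ as an inverse limit of $\kappa$ countable groups. So $\Gamma$ is the automorphism group of a structure of size $\kappa$: take the disjoint union of those groups, with a predicate for each, all right translations, and the bonding maps. By Fact 1, choose a field $F$ of cardinality $\kappa$ with $\operatorname{Aut}F=\Gamma$. Define
$$K=\operatorname{Aut}\mathrm{PSL}_3(F),\qquad X=\mathrm{PGL}_3(F)\rtimes E^*\trianglelefteq K,\qquad G=\mathbb Z/2\times X .$$

Then $|G|=\kappa$, $|Z(G)|=2$ and $|K|\le\lambda$. The group $K=\operatorname{Aut}X$ is complete and has no nontrivial abelian normal subgroup. We regard $\Gamma$-modules as $K$-modules through the projection $K\to\Gamma$.

The quotient $\mathrm{PGL}_3(F)/\mathrm{PSL}_3(F)$ has exponent dividing 3, so $\operatorname{Hom}(X,\mathbb F_2)=E$. Lemma 1 gives $G_1=E\rtimes K$.

### The tower

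Put $M_0=E$ and $M_{\alpha+1}=Z^1(K,M_\alpha)$, taking unions at limits. Here $K$ acts by $(xz)(x')=x\,z(x^{-1}x'x)$, and $y\in M_\alpha$ is identified with the coboundary $x\mapsto y-xy$. The cocycle identity gives
$$z-xz=z(x)\qquad(z\in M_{\alpha+1},\ x\in K).\tag{9}$$
By induction using (9), $M_\alpha^K=0$ for all $\alpha$, so these identifications are injective. Also $K$ acts trivially on each $M_{\alpha+1}/M_\alpha$.

We claim $\operatorname{Aut}_K(M_\alpha)=1$. A $K$-automorphism $\varphi$ preserves $E$, because $E$ is irreducible and nontrivial while all later factors are trivial modules. It fixes $E$ pointwise, since $\operatorname{End}_K(E)=\mathbb F_2$. If it fixes $M_\beta$ pointwise, then $\varphi-1$ maps $M_{\beta+1}$ into $M_\alpha^K=0$. The claim follows by induction.

The subgroup $M_\alpha$ is the largest abelian normal subgroup of $M_\alpha\rtimes K$, and $K$ is complete. Lemma 1 now gives, by induction,
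$$G_{1+\alpha}=M_\alpha\rtimes K,$$
with the inclusions as natural maps.

Since $|K|\le\lambda$, every cocycle $K\to M_{\lambda^+}$ takes values in some $M_\alpha$ with $\alpha<\lambda^+$. By (9) it is a coboundary in $M_{\lambda^+}$. Thus $\tau(G)\le\lambda^+$.

### Reduction to a fixed-point series

Define $A^*_0=0$ and $A^*_{\alpha+1}/A^*_\alpha=(A^*/A^*_\alpha)^W$, taking unions at limits. The groups $A^*_\alpha\rtimes W$ form the normalizer tower of $W$ in $A^*\rtimes W$. Series of this kind are also used in [HK].

Make $N=E\oplus A^*$ a $\Gamma$-module as follows. The group $\mathrm{GL}(E)\times W$ acts naturally, $E^*$ acts trivially, and $u\otimes a$ sends $(u',f)$ to $(u'+f(a)u,\ f)$. Then $N^K=0$. Put $N_\alpha=E\oplus A^*_\alpha$.

Extend the identity of $E$ to maps $i:N_\alpha\to M_\alpha$ by setting, for $n\in N_{\alpha+1}$,
$$i(n)=\big(x\mapsto i(n-xn)\big).$$
These maps extend one another. They are $K$-linear by (9), and injective because $N^K=0$.

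Moreover, $i(n)\in M_\beta$ implies $n\in N_\beta$. For $\beta=0$ this is injectivity, and the limit step is immediate. If $i(n)\in M_{\beta+1}$, then $i(n-xn)\in M_\beta$ for all $x$. By induction $n-xn\in N_\beta$ for all $x$, so $n\in N_{\beta+1}$.

Hence $A^*_{\alpha+1}\ne A^*_\alpha$ implies $M_{\alpha+1}\ne M_\alpha$. It remains to show that the series $(A^*_\alpha)$ does not stop before $\lambda^+$.

### Reading off ranks

Let $\bar W$ and $\bar A$ be the ultrapowers of $W_0$ and $A_0$ by a regular ultrafilter on $\kappa$. Then $\bar A^*$ is a submodule of $A^*$ on which $W$ acts through $\bar W$. By Fact 4, $\bar W$ has a basis $(w_j)_{j<\lambda}$. For finite $p\subseteq\lambda$, put
$$x_p=\prod_{j\in p}(1+w_j)\in\bar A .$$

Fix $\gamma<\lambda^+$. Identify the tree of nonempty finite decreasing sequences of ordinals below $\gamma$ with a subset of $\lambda$. Let $\mathcal T$ be the set of finite chains in this tree, including the empty chain. It is closed under subsets and has no infinite strictly increasing sequence. So we may define
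$$\operatorname{rk}(p)=\sup\{\operatorname{rk}(p\cup\{j\})+1:\ j\notin p,\ p\cup\{j\}\in\mathcal T\}.$$
By induction on $\beta$, the chain of nonempty initial segments of a sequence ending in $\beta$ has rank at least $\beta$. Hence $\operatorname{rk}(\varnothing)\ge\gamma$.

The elements $x_p$, $p\in\mathcal T$, are linearly independent modulo $\sum_{q\notin\mathcal T}x_q\bar A$. Indeed, by Łoś's theorem, a nontrivial relation would hold in a coordinate where the finitely many $w_j$ involved are independent. Extend them to a basis of $W_0$. The corresponding squarefree monomials in the elements $1+w$ form a basis of $A_0$. Since $(1+w)^2=0$, the ideal $x_qA_0$ is spanned by the monomials whose index sets contain $q$. No member of $\mathcal T$ contains a set $q\notin\mathcal T$, so there is no such relation.

We can therefore choose $f\in\bar A^*$ with $f(x_p)=1$ for $p\in\mathcal T$ and $f(x_q\bar A)=0$ for $q\notin\mathcal T$. Put $f_p(a)=f(x_pa)$. Then $f_p\ne0$ exactly when $p\in\mathcal T$, and
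$$(w_j-1)f_p=\begin{cases}f_{p\cup\{j\}}&\text{if } j\notin p,\\ 0&\text{if } j\in p.\end{cases}$$

The $w_j$ generate $\bar W$. So induction on $\alpha$ gives, for $p\in\mathcal T$,
$$f_p\in A^*_\alpha\iff\operatorname{rk}(p)<\alpha .$$
Thus $f_\varnothing$ enters the series, but only after stage $\gamma$. As $\gamma<\lambda^+$ was arbitrary, $\tau(G)=\lambda^+=(2^\kappa)^+$. ∎
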